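\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\title{Universal Large $N$ Dynamics of Chern-Simons Vortices\\
in the Holomorphic Burgers' Hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The motion of $N$ Abelian Chern-Simons vortices under an arbitrary
finite combination of flows of the holomorphic Burgers' hierarchy is
solved in the limit of large $N$. It is proved that at all complex times
the distribution of vortices converges to a limit which depends only on
the initial distribution, provided that the latter has no singular
continuous part. The limiting potential is a minimax over networks of
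contours carrying generalized Airy kernels. A result of this kind was
known for the second flow and initial distributions with Lipschitz Cauchy
transform, and even for that flow the absolutely continuous case was
open. The proof combines the Galilean boost of the hierarchy with a
theorem on lower envelopes of subharmonic functions. The results are
applied to vortex patches, to vortex lattices and the multiplicative heat
flow, and to iterated B\"acklund transformations, where they prove the
universality conjecture for repeated differentiation for all absolutely
continuous distributions. For vortex sheets universality fails in every
flow, but the same minimax is shown to govern randomly placed vortices.
\end{abstract}

\section{Gas of Chern-Simons Vortices}

Pashaev and Gurkan \cite{PG} showed that the Abelian Chern-Simons theory
in the Coulomb gauge carries the flows of the anti-holomorphic Burgers'
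hierarchy. The substitution $A=\overline{\Phi_z/\Phi}$ for the complex
gauge field turns these flows into the linear equations
\be \partial_{s_j}\Phi=\partial_z^j\Phi . \label{hier}\ee
The zeroes of $\Phi$ are vortices of equal strength, so the statistical
magnetic field is proportional to their counting measure. For $j=2$ they
form a complex Calogero-Moser system \cite{Chood}, \cite{Calogero}. In
\cite{PG} the vortex positions are found for special initial data, such
as $\Phi=z^N$, which produces the Kampe de Feriet polynomials. Here we
determine how the vortices are distributed for general initial data when
their number $N$ is large.

The natural scale of times is $s_j=t_jN^{1-j}$. With
\be D=\frac1N\,\partial_z,\qquad
\omega(p)=\sum_{j=1}^n t_jp^j,\qquad t_j\in\C,\quad t_n\neq0,\quad n\ge2,
\ee
the solution of (\ref{hier}) with initial value $f_N$ is
\be \Phi_N=e^{N\omega(D)}f_N . \label{flow}\ee
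By the vortex distribution of a function we mean the counting measure of
its zeroes divided by $N$. A measure has no singular continuous part if
it is the sum of an absolutely continuous measure and at most countably
many point masses.

\begin{thm}\label{T1}
Let $f_N$ be any polynomials of degree $N$ whose vortex distributions
converge weakly to a probability measure $\mu$ on $\C$ with no singular
continuous part. Then for every $\omega$ the vortex distributions of
$\Phi_N$ converge weakly to the probability measure $\Delta U/2\pi$,
where $U$ is determined by $\mu$ and $\omega$ through formula
(\ref{minimax}) below.
\end{thm}

For $n=2$ this problem has been studied as the heat flow of polynomials.
Hall and Ho \cite{HH} conjectured convergence for compactly supported
$\mu$ with Lipschitz Cauchy transform. Random models were treated in
\cite{HHJK}, \cite{Assiotis}, \cite{Jalowy}, and powers of a fixed
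polynomial in \cite{HJK}. The closest work to ours is that of Hall and Vu
\cite{HV}, who proved the conjecture for all times and expressed the
limit as a minimax over contours. Formula (\ref{minimax}) extends their
idea to the hierarchy. They suggest that absolute continuity of $\mu$
might suffice \cite[Remark 1.13]{HV}, and they leave aside the
multiplicative form of the conjecture. Theorem \ref{T1} answers the first
question, with no condition on the density or the support, and Section 7
treats the second. For $n\ge3$ we know of no earlier result for general
complex zeroes; for operators preserving real zeroes see \cite{CJ}.

The all-time proof in \cite{HV} works at a selected saddle point. Under
our hypothesis the potential of $\mu$ may equal $-\infty$ on a dense set,
and such an analysis is not available. Instead we construct an almost
optimal contour from the solution itself by the maximum principle.

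\section{Airy Kernels and Contour Networks}

We say that a sequence of holomorphic functions $f_N$ has {\em exponent}
$u$ if $N^{-1}\log|f_N|$ converges in $L^1_{loc}$ to the subharmonic
function $u$. We also admit $u\equiv-\infty$, meaning locally uniform
convergence to $-\infty$, and count this function as subharmonic. The
index $N$ may run over a subsequence. The following facts are standard
(\cite[Section 4.1]{Hor}, \cite[Sections 3.8 and 5.4]{Ransford}).

\begin{itemize}
\item[(S1)] If $N^{-1}\log|f_N|$ is locally uniformly bounded above in a
domain, then a subsequence has an exponent.
\item[(S2)] Let $f_N$ have exponent $u$. Then $\limsup N^{-1}\log|f_N|=u$
almost everywhere. If $u\le h$ on a compact set, with $h$ continuous,
then $N^{-1}\log|f_N|\le h+o(1)$ uniformly on this set. If
$u\not\equiv-\infty$, the vortex distributions converge vaguely to
$\Delta u/2\pi$.
\item[(S3)] An inequality between subharmonic functions which holds
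almost everywhere holds everywhere. The value $u(\zeta)$ is the upper
limit of $u$ along any segment ending at $\zeta$. If $u(\zeta)>c$, then
$u>c$ on some arbitrarily small circles centered at $\zeta$.
\end{itemize}

To cover vortices and lattices together, we assume that the $f_N$ are
entire and that, for some constants $c_0$ and $B>0$,
\be |f_N(w)|\le e^{N(c_0+B|w|)},\qquad
f_N \mbox{ has exponent } u\not\equiv-\infty,\qquad
\mu=\frac{\Delta u}{2\pi}. \label{A}\ee
Constants denoted by $C$ do not depend on $N$.

If $|f(w)|\le e^{N(c+B|w-z_0|)}$, then Cauchy's inequality on a circle of
radius $k/(NB)$ gives $|D^kf(z)|\le (eB)^ke^{N(c+B|z-z_0|)}$. Hence for
any entire $g$
\be |g(D)f(z)|\le 2\,e^{N(c+B|z-z_0|)}\max_{|p|=2eB}|g(p)| .
\label{E}\ee
In particular $\Phi_N$ is well defined and obeys the bound in (\ref{A})
with the same $B$ and a new $c_0$. Below, $v$ denotes the exponent of a
subsequence of $\Phi_N$.

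\begin{lem}\label{rev}
There is $C=C(B,\omega)$ such that if $v(z)\le c+|z-z_0|$ for all $z$,
then $u(z_0)\le c+C$. In particular $v\not\equiv-\infty$.
\end{lem}

\begin{proof}
For large $N$ we have $|\Phi_N(z)|\le e^{N(c+1+(B+1)|z-z_0|)}$. This
follows from the growth bound outside a large disk and from (S2) inside
it. Now apply (\ref{E}) to $f_N=e^{-N\omega(D)}\Phi_N$.
\end{proof}

Let $\theta_1,\dots,\theta_n$ be the directions in which
$t_ne^{in\theta}>0$. Let $\gamma_j$ be the contour which comes from
infinity to $0$ along $\arg p=\theta_j-\pi/n$ and returns along
$\arg p=\theta_j+\pi/n$. These contours satisfy $\sum_j\gamma_j=0$. Their
rational combinations form a countable vector space $\Lambda$ of
dimension $n-1$. To each $\gamma\in\Lambda$ corresponds the generalized
Airy kernel
\be K_\gamma(x)=\int_\gamma e^{N(\omega(p)-px)}\,dp , \ee
which is entire in $x$ and linear in $\gamma$. The finitely many critical
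values of $\omega'$ are called turning points. Away from them the
equation $\omega'(p)=x$ has simple roots $p_\alpha(x)$,
$\alpha=1,\dots,n-1$, which define the local harmonic functions
\be h_\alpha(x)=\re\,[\omega(p_\alpha(x))-xp_\alpha(x)],\qquad
2\partial_xh_\alpha=-p_\alpha . \ee

\begin{lem}\label{ker}
Every $K_\gamma$, $\gamma\ne0$, has an exponent $k_\gamma$. On bounded
sets the functions $k_\gamma$ are bounded and Lipschitz, uniformly in
$\gamma$. Near any $x_0$ which is not a turning point there is a basis
$\eta_1,\dots,\eta_{n-1}$ of $\Lambda$ such that
\be k_\gamma=\max\{h_\alpha:\ q_\alpha\neq0\}\qquad\mbox{for }
\gamma=\sum_\alpha q_\alpha\eta_\alpha . \label{kmax}\ee
\end{lem}

\begin{proof}
Put $W(p)=\omega(p)-px_0$. Choose a small angle $\vartheta$ such that the
half-lines $W(p_\alpha)-e^{i\vartheta}(0,\infty)$ contain no critical
value of $W$. The two lifts of such a half-line starting at $p_\alpha$
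form a contour $\eta_\alpha$. Its ends lie in the sectors where
$e^{N\omega}$ decays, so it defines an element of $\Lambda$. On it
$\re W$ has a unique maximum, at $p_\alpha$, and this maximum is
nondegenerate. By the saddle point method
$N^{-1}\log|K_{\eta_\alpha}|\to h_\alpha$ uniformly near $x_0$.

The $h_\alpha$ have different gradients, so they are distinct almost
everywhere. At such points one term dominates in any nontrivial
combination of the $K_{\eta_\alpha}$. Thus the $\eta_\alpha$ are
independent and form a basis, and $N^{-1}\log|K_\gamma|$ converges almost
everywhere to (\ref{kmax}). By (S1) it converges in $L^1_{loc}(\C)$. The
uniform bounds hold because the roots $p_\alpha(x)$ are bounded for
bounded $x$.
\end{proof}

We put $k_0=-\infty$. Let $\ell_j$ be the ray $\arg w=-\theta_j$,
oriented outwards. Translate $\gamma_j$ by $Re^{i\theta_j}$. On the new
contour $\re(pe^{-i\theta_j})\ge R$, since $\pi/n\le\pi/2$. Therefore,
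for every $R>0$ and for $z$ in a bounded set,
\be |K_{\gamma_j}(w-z)|\le e^{N(C_R-R|w|)},\qquad w\in\ell_j .
\label{tail}\ee
For $R>B$ and $p$ on the translated contour,
$N\int_{\ell_j}f_N(w)e^{-Npw}dw$ equals the Borel transform
$\hat f_N(p)=\sum_kD^kf_N(0)p^{-k-1}$. The sum of the translated contours
can be deformed to the circle $|p|=R$. So P\'olya's formula
$g(D)f_N(z)=\frac1{2\pi i}\oint g(p)e^{Npz}\hat f_N(p)\,dp$ \cite{Boas}
gives
\be \Phi_N(z)=\frac N{2\pi i}\sum_{j=1}^n\int_{\ell_j}
f_N(w)K_{\gamma_j}(w-z)\,dw . \label{star}\ee

The star of rays in (\ref{star}) can be deformed. A {\em network}
$\Gamma$ is a finite collection of oriented edges $e$ with labels
$\gamma_e\in\Lambda$. It consists of segments and of $n$ tails, the
$j$-th tail being a terminal part of $\ell_j$ with label $\gamma_j$. At
every vertex the sums of the incoming and of the outgoing labels must be
equal. A primitive of $f_NK_\gamma$ can be chosen linear in $\gamma$, so
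the contributions of the vertices cancel, and for every network
\be \Phi_N(z)=\frac N{2\pi i}\sum_{e\in\Gamma}\int_e
f_N(w)K_{\gamma_e}(w-z)\,dw . \label{net}\ee
We define
\be U(z)=\inf_\Gamma\ \max_{e\in\Gamma}\ \sup_{w\in e}\
[\,u(w)+k_{\gamma_e}(w-z)\,] , \label{minimax}\ee
and call the quantity under the infimum the height of $\Gamma$ at $z$.
For $\omega=t_2p^2$ there is one kernel, with $k(x)=-\re(x^2/4t_2)$, and
(\ref{minimax}) reduces to a minimax over paths joining the two tails.

\begin{thm}\label{T2}
Assume (\ref{A}), and let $\mu$ have no singular continuous part. Then
$U$ is subharmonic, $U\not\equiv-\infty$, and $\Phi_N$ has exponent $U$.
\end{thm}

One half of this statement needs no assumption on $\mu$.

\begin{lem}\label{up}
Under (\ref{A}), $v\le U$ everywhere.
\end{lem}

\begin{proof}
Let $\Gamma$ have height less than $c$ at $z_0$. By (\ref{tail}), remote
parts of the tails contribute $O(e^{Nc})$ to (\ref{net}). The remaining
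part of each edge is compact. On it, (S2) and the continuity of
$k_{\gamma_e}$ give, for $z$ near $z_0$ and large $N$,
$$N^{-1}\log|K_{\gamma_e}(w-z)|\le k_{\gamma_e}(w-z_0)+\varepsilon,\qquad
N^{-1}\log|f_N(w)|\le c-k_{\gamma_e}(w-z_0)+\varepsilon .$$
Hence $v\le c+2\varepsilon$ near $z_0$.
\end{proof}

\section{Lower Envelope of Two Potentials}

We call three subharmonic functions {\em balanced} if each is at most the
maximum of the other two. Equivalently, their three pairwise maxima
coincide. If three holomorphic sequences have sum zero, their exponents
are balanced, by the triangle inequality and (S3). This way of treating
linear relations comes from the approach of Eremenko and Sodin to value
distribution theory \cite{ES}. We use two published results.

\begin{itemize}
\item[(R1)] (Eremenko, Fuglede and Sodin \cite{EFS}.) Let
$w_1,\dots,w_q\not\equiv-\infty$ be subharmonic in a plane domain, and
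suppose that $\max(w_i,w_j)=w$ for all $i\neq j$. Then
$w+\min_jw_j=\sum_jw_j-(q-2)w$ has nonnegative distributional Laplacian.
We need only $q=3$.
\item[(R2)] (Ambrosio, Ponce and Rodiac \cite{APR}.) If $d\in L^1_{loc}$
and $\Delta d$ is a locally finite signed measure, then the density of
the absolutely continuous part of $\Delta d$ vanishes almost everywhere
on $\{d=0\}$.
\end{itemize}

\begin{lem}\label{min}
Let $a,b,F$ be balanced in a domain, let $F\not\equiv-\infty$, and let
$\Delta F$ have no singular continuous part. Then $\min(a,b)$ is
subharmonic.
\end{lem}

\begin{proof}
We may assume $a,b\not\equiv-\infty$. Put $M=\max(a,b)$. Then
$\min(a,b)=a+b-M$ almost everywhere, so its Laplacian is a signed measure
$\nu$. By (R1), $\nu\ge-\Delta F$. Hence the singular continuous part of
$\nu$ is nonnegative.

By (R2), the density of $\nu$ agrees almost everywhere with that of
$\Delta a$ on $\{a\le b\}$ and with that of $\Delta b$ on $\{b\le a\}$.
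So it is nonnegative too.

Finally, the mass of $\Delta a/2\pi$ at a point $\zeta$ is the limit of
$\max_{|w-\zeta|=r}a(w)/\log r$ as $r\to0$. Since $M\ge a$, we get
$\Delta M(\{\zeta\})\le\Delta a(\{\zeta\})$, and the atoms of $\nu$ are
nonnegative.

Thus $\nu\ge0$, and $\min(a,b)$ agrees almost everywhere with a
subharmonic function $s$. By (S3), $s+M=a+b$ and $s\le a$ everywhere. The
first relation gives $s=\min(a,b)$ where $M$ is finite, and the second
gives it where $M=-\infty$.
\end{proof}

The balanced triple $\im z$, $-\im z$, $|\im z|$ shows that the lemma
fails when $\Delta F$ is a vortex sheet. This lemma is the only place
where the assumption on $\mu$ enters.

\section{Galilean Boost and Optimal Networks}

Now we prove Theorem \ref{T2}. Fix $z_0$ and a subsequence along which
$\Phi_N$ has exponent $v$. The functions
$G_\gamma(w)=f_N(w)K_\gamma(w-z_0)$ have exponents
$F_\gamma(w)=u(w)+k_\gamma(w-z_0)$. Consider the Cauchy integral over the
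star,
\be \Psi(\zeta)=\frac1{2\pi i}\sum_{j=1}^n\int_{\ell_j}
\frac{G_{\gamma_j}(w)}{w-\zeta}\,dw . \label{cauchy}\ee
The rays divide the plane into sectors $S_1,\dots,S_n$. Since
$\sum\gamma_j=0$, we can give the sectors labels
$\sigma_1,\dots,\sigma_n\in\Lambda$ so that the label on the left of
$\ell_j$ minus the label on its right is $\gamma_j$.

By the Sokhotski-Plemelj formula, the function equal to
$\Psi-G_{\sigma_j}$ in $S_j$ has no jump across the rays. It grows at
most logarithmically at the origin, so it is an entire function $\Psi_0$.
We put
\be \Psi_\gamma=\Psi_0+G_\gamma\quad(\gamma\in\Lambda),\qquad
\mbox{so that }\ \Psi_{\sigma_j}=\Psi\ \mbox{ in } S_j . \ee
On bounded sets $|\Psi_\gamma(\zeta)|\le e^{C_\gamma N}/d(\zeta)$, where
$d$ is the distance to the star. As $\log d$ is locally integrable, the
mean value inequality bounds $N^{-1}\log|\Psi_\gamma|$ above, locally
uniformly. By (S1) and a diagonal argument we may assume that every
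$\Psi_\gamma$ has an exponent $\psi_\gamma$. Then
\be \psi_\gamma,\ \psi_{\gamma'},\ F_{\gamma-\gamma'}
\quad\mbox{are balanced for all }\gamma,\gamma'\in\Lambda .
\label{bal}\ee
We study the upper semicontinuous function
\be \phi=\inf_{\gamma\in\Lambda}\psi_\gamma . \ee
First we bound it near infinity.

\begin{lem}\label{inf}
If $c>v(z_0)$, then outside some disk $\psi_{\sigma_j}\le c$ on the
closed sector $\bar S_j$, for every $j$.
\end{lem}

\begin{proof}
By (S2), $|\Phi_N|\le e^{Nc}$ near $z_0$ for large $N$. Together with the
growth bound this gives $|\Phi_N(z)|\le e^{N(c+B'|z-z_0|)}$ for all $z$
and some $B'$. Multiplication of the initial value by an exponential acts
on the solution as the Galilean boost of the hierarchy, whose generator
$z+\omega'(D)$ is used in \cite{PG} to create vortices:
\be e^{N\omega(D)}\big(e^{N\lambda(z-z_0)}f_N\big)=
e^{N\lambda(z-z_0)}\,e^{N[\omega(D+\lambda)-\omega(D)]}\Phi_N .
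\label{boost}\ee
By (\ref{E}), the value of (\ref{boost}) at $z_0$ has modulus at most
$2e^{N(c+C|\lambda|)}$ for $|\lambda|\le1$. By (\ref{star}), this value
equals $\sum_kM_k(N\lambda)^k/k!$, where
$$M_k=\frac N{2\pi i}\sum_j\int_{\ell_j}(w-z_0)^kG_{\gamma_j}(w)\,dw .$$
Cauchy's inequality on $|\lambda|=k/N$ gives $|M_k|\le2e^{Nc}e^{Ck}$ for
$0\le k\le N$. Substitute into (\ref{cauchy}) the identity
$$\frac1{w-\zeta}=-\sum_{k<N}\frac{(w-z_0)^k}{(\zeta-z_0)^{k+1}}
+\frac{(w-z_0)^N}{(\zeta-z_0)^N(w-\zeta)} .$$
For $|\zeta-z_0|\ge2e^C$ the sum contributes $O(e^{Nc})$. By (\ref{tail})
the last term contributes at most $(C'/|\zeta-z_0|)^N/d(\zeta)$. Hence
$\psi_{\sigma_j}\le c$ in $S_j$ for large $|\zeta|$. By (S3) the bound
extends to the boundary rays.
\end{proof}

\begin{lem}\label{sub}
The function $\phi$ is subharmonic in any domain where $\mu$ has no
singular continuous part.
\end{lem}

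\begin{proof}
Let $Z$ be the finite set of $\zeta$ for which $\zeta-z_0$ is a turning
point. First we work in a small disk outside $Z$, and use the basis of
Lemma \ref{ker} to identify $\Lambda$ with $\mathbb Q^{n-1}$. A box is a
product $P=P_1\times\dots\times P_{n-1}$ of nonempty finite subsets of
$\mathbb Q$. We show by induction on the number of its elements that
$\psi_P=\min_{\gamma\in P}\psi_\gamma$ is subharmonic.

If $P$ has more than one element, split some $P_\alpha$ into two nonempty
parts. This splits $P$ into boxes $P'$ and $P''$. Each element of either
box differs from some element of the other only in the coordinate
$\alpha$. So (\ref{kmax}) and (\ref{bal}) give
$$\psi_{P'}\le\max(\psi_{P''},F_{\eta_\alpha}),\qquad
\psi_{P''}\le\max(\psi_{P'},F_{\eta_\alpha}).$$
Any $\gamma'\in P'$ and $\gamma''\in P''$ differ in the coordinate
$\alpha$. So
$F_{\eta_\alpha}\le F_{\gamma'-\gamma''}\le
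\max(\psi_{\gamma'},\psi_{\gamma''})$, and therefore
$F_{\eta_\alpha}\le\max(\psi_{P'},\psi_{P''})$. Thus
$\psi_{P'},\psi_{P''},F_{\eta_\alpha}$ are balanced. Since
$F_{\eta_\alpha}-u$ is harmonic, Lemma \ref{min} shows that $\psi_P$ is
subharmonic. Exhausting $\Lambda$ by boxes, we obtain $\phi$ as a
decreasing limit of subharmonic functions.

Now let $\zeta_0\in Z$. As $\phi$ is bounded above near $\zeta_0$, it has
a subharmonic extension from a punctured disk, with value
$\limsup_{\zeta\to\zeta_0}\phi$ at the center. By upper semicontinuity it
is enough to prove $\phi(\zeta_0)\le c$ for every $c$ above this upper
limit.

Suppose $u(\zeta_0)$ is finite. By (S3) and Lemma \ref{ker} there is a
small circle around $\zeta_0$ on which $\phi<c$,
$|u-u(\zeta_0)|<\varepsilon$, and all $k_\gamma(\cdot-z_0)$,
$\gamma\neq0$, oscillate by less than $\varepsilon$. Cover it by finitely
many open arcs, on each of which some $\psi_\gamma$ is less than $c$. If
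the arcs of $\gamma$ and $\gamma'$ meet, then $F_{\gamma-\gamma'}<c$ at a
common point by (\ref{bal}). Hence $F_{\gamma-\gamma'}<c+3\varepsilon$ on
the whole circle. Passing from arc to arc with (\ref{bal}), we find that
each of the chosen $\psi_\gamma$ is less than $c+3\varepsilon$ on the
whole circle, and so at $\zeta_0$. If $u(\zeta_0)=-\infty$, then all
$F_\gamma$ are less than $c$ on a small circle, and the same argument
applies.
\end{proof}

The next lemma converts a bound on $\phi$ into a network, and conversely.

\begin{lem}\label{grid}
$\ \sup\phi\le U(z_0)\le\max(\sup\phi,\,v(z_0))$.
\end{lem}

\begin{proof}
Let $c>\max(\sup\phi,v(z_0))$. Take a closed square $Q$ whose interior
contains the origin and the closed disk of Lemma \ref{inf}. The open sets
$\{\psi_\gamma<c\}$ cover $Q$. Divide $Q$ into closed squares so small
that each lies in one of these sets, and label it by the corresponding
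$\gamma$. Label the region $S_j\setminus Q$ by $\sigma_j$.

Give each edge of this partition of the plane the label on its left minus
the label on its right. The differences around a vertex sum to zero, and
the tails receive the labels $\gamma_j$, so we obtain a network. On an
edge between cells labelled $\gamma$ and $\gamma'$ we have
$F_{\gamma-\gamma'}\le\max(\psi_\gamma,\psi_{\gamma'})\le c$. Hence
$U(z_0)\le c$.

Conversely, let $\Gamma$ have height less than $c$. The Cauchy integral
(\ref{cauchy}), taken over $\Gamma$ instead of the star, is
$O(e^{Nc})$ locally uniformly off $\Gamma$, as in Lemma \ref{up}. By
Cauchy's formula it equals one of the $\Psi_\gamma$ in each component of
the complement of $\Gamma$ and the star. So $\psi_\gamma\le c$ in this
component, and by (S3) on its closure. Thus $\phi\le c$ everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Lemma \ref{sub}, $\phi$ is subharmonic in the plane. By Lemma
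\ref{inf} and the maximum principle, $\sup\phi\le v(z_0)$. Lemma
\ref{grid} then gives $U(z_0)\le v(z_0)$, and Lemma \ref{up} gives
equality. Since $z_0$ was arbitrary, every subsequential exponent of
$\Phi_N$ equals $U$. By (S1) the whole sequence has exponent $U$, and
$U\not\equiv-\infty$ by Lemma \ref{rev}.
\end{proof}

\section{N-Vortex System}

For $N$ vortices at the points $z_1,\dots,z_N$, which may depend on $N$,
we normalize
\be f_N(w)=\prod_{k=1}^N\frac{w-z_k}{\max(1,|z_k|)},\qquad
u(w)=\int\log\frac{|w-\zeta|}{\max(1,|\zeta|)}\,d\mu(\zeta).
\label{poly}\ee
Then $|f_N(w)|\le(1+|w|)^N$. The integrand in (\ref{poly}) is a
continuous function of $\zeta$ on the Riemann sphere with values in
$L^1_{loc}$. Hence weak convergence of the vortex distributions to $\mu$
implies (\ref{A}).

\begin{proof}[Proof of Theorem \ref{T1}]
Theorem \ref{T2} gives vague convergence, and we must check that no mass
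escapes to infinity. The polynomial $\Phi_N$ has degree $N$ and is
$O(e^{CN})$ on the unit disk, so $v\le\log^+|z|+C$. For such a function
the total mass $\kappa\le1$ of $\Delta v/2\pi$ is the limiting slope of
the convex function $\log r\mapsto\max_{|z|=r}v$. Therefore
$v(z)\le\kappa\log(1+|z|)+C$. The right side is 1-Lipschitz, so Lemma
\ref{rev} gives $u(z)\le\kappa\log(1+|z|)+C'$. As $\mu$ has mass one,
$\kappa=1$.
\end{proof}

Since point masses are allowed, the special solutions of \cite{PG}
describe the long time behaviour of general configurations. Let the
initial vortex distributions form any tight sequence, and take
$\omega=\tau_Np^n$ with $\tau_N\to\infty$. The rescaling
$z\to z/\tau_N^{1/n}$ replaces $\omega$ by $p^n$ and makes the initial
distributions converge to the point mass at the origin. By Theorem
\ref{T1}, the rescaled vortices have the same limiting distribution as
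the zeroes of the Kampe de Feriet polynomials
\be H^{(n)}_N(z,N^{1-n})=e^{ND^n}z^N , \ee
however slowly $\tau_N$ grows.

\section{Dispersionless Hierarchy and Vortex Patches}

For regular data and small times the limit is explicit. For polynomials
and $n=2$ the next statement is contained in \cite[Theorem 1.5]{HV}.

\begin{thm}\label{T3}
Assume (\ref{A}). Let $m=2\partial u$ be bounded and Lipschitz, and let
$\omega'\circ m$ have Lipschitz constant $\kappa<1$. Put
$T(w)=w-\omega'(m(w))$. Then
\be U(T(w))=u(w)+\re\,[\omega(m(w))-m(w)\,\omega'(m(w))],
\label{char}\ee
and $\Delta U/2\pi$ is the image of $\mu$ under $T$.
\end{thm}

\begin{proof}
The map $T$ is a bi-Lipschitz homeomorphism of the plane which preserves
orientation. Define $V(T(w))$ by the right side of (\ref{char}).
Differentiation gives $d(V\circ T)=\re(m\,dT)$ almost everywhere, so
$2\partial V=m\circ T^{-1}$. We may assume $|m|\le B$. Let $L>0$ be a
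Lipschitz constant of $m$, let $M=\max_{|p|\le5B}|\omega''|$, and suppose
first that $ML<1/2$.

Fix $w$ and put $p=m(w)$, $z=T(w)$. Expand
$$f_N(w+s)e^{-Nps}=\sum a_ks^k,\qquad
e^{N[\omega(p+q)-(p+q)\omega'(p)]}=\sum b_kq^k .$$
Then $\Phi_N(z)=\sum_k k!\,N^{-k}a_kb_k$. We estimate $a_k$ on $|s|=r$
and $b_k$ on $|q|=\rho$, where $\rho=\min(Lr,4B)$ and $r\rho=k/N$. We
have $u(w+s)-\re(ps)\le u(w)+r\rho/2$, the Taylor remainder of $\omega$
is at most $M\rho^2/2\le MLr\rho/2$, and $k!\le e(k+1)(k/e)^k$. So by
(S2) the $k$-th term is at most
\be e(k+1)\exp N\big[V(z)-\tfrac12(1-ML)\,r\rho+o(1)\big],
\label{term}\ee
uniformly for bounded $r$. For large $r$ the growth bound in (\ref{A})
gives instead $e(k+1)e^{CN-k/2}$. Hence
$\limsup N^{-1}\log|\Phi_N(z)|\le V(z)$, and so $U\le V$.

This estimate uses only that $ML<1$ and that the exponent of $f_N$ is at
most $u$. If that exponent were strictly less than $u$ at $w$, the
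conclusion at $z$ would be strict. Indeed, the terms with small $r$ would
gain a fixed amount in the exponential, and the others gain one in
(\ref{term}).

Apply this to the inverse flow $f_N=e^{-N\omega(D)}\Phi_N$, with $V$ in
place of $u$. This is allowed because $2\partial V$ has Lipschitz
constant at most $2L$. If $U<V$ at some point, then the same holds on an
open set, and $\limsup N^{-1}\log|f_N|<u$ on its preimage under $T$. This
contradicts (S2). Thus $U=V$.

In general we split $\omega$ into many equal parts and apply them
successively. The constant $B$ is unchanged, and the intermediate
gradients have Lipschitz constants at most $L/(1-\kappa)$. So the
previous case applies at each step. Finally,
$dm\wedge dT=dm\wedge dw$ almost everywhere. Since
$\bar\partial m=\pi\mu$, this says that $T$ carries $\mu$ to
$\Delta U/2\pi$.
\end{proof}

Differentiating (\ref{char}) also in the times gives
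$dU=\re(m\,dz+\sum_jm^jdt_j)$. So in this range $U$ solves the
dispersionless potential Burgers' hierarchy
\be 2\partial_{t_j}U=(2\partial_zU)^j . \label{HJ}\ee

As an example take vortices filling the unit disk uniformly, and
$\omega=tp^n$. Here $m=\bar w$ inside the disk and $m=1/w$ outside, so
$\kappa=n(n-1)|t|$. For $\kappa<1$ the vortices fill the image of the
disk, with density $\varrho$, where
\be T(w)=w-nt\,\bar w^{\,n-1},\qquad
\varrho(T(w))=\frac1{\pi(1-\kappa^2|w|^{2n-4})} . \ee
As $\kappa\to1$ the boundary becomes a hypocycloid with $n$ cusps. For
later times the distribution is given by (\ref{minimax}).

\section{N-Vortex Lattices}

A system of $N$ periodic vortex chains, as in \cite{PG}, corresponds to
\be f_N(w)=\prod_{k=1}^N\frac{\sin(w-z_k)}{\cosh(\im z_k)},\qquad
|f_N(w)|\le e^{N|\im w|} . \ee
The flow multiplies each Fourier coefficient by a nonzero number, so
$\Phi_N$ is again proportional to a product of $N$ sines.

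\begin{thm}\label{T4}
Let the distributions of the $z_k$ on the cylinder $\C/\pi\mathbb Z$
converge weakly to a probability measure with no singular continuous
part. Then for every $\omega$ the distributions of the chains of $\Phi_N$
converge weakly to the probability measure $\Delta U/2\pi$ on the
cylinder.
\end{thm}

\begin{proof}
Condition (\ref{A}) follows as in Section 5, with $u$ the integral of
$\log(|\sin(w-\zeta)|/\cosh\im\zeta)$ against the limit measure. So
Theorem \ref{T2} applies. The function $M(y)=\max_xU(x+iy)$ is convex and
at most $|y|+C$, hence 1-Lipschitz. The mass of $\Delta U/2\pi$ per
period is half the difference of its slopes at $\pm\infty$. For $u$ the
corresponding slopes are $\pm1$, and Lemma \ref{rev} gives
$u(z)\le M(\im z)+C$. So the slopes of $M$ are also $\pm1$, and no mass
is lost.
\end{proof}

The multiplicative heat flow of Hall and Ho \cite{HH} acts on polynomials
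$P(y)$ of degree $N$ by
$$\exp\Big\{-\frac{\tau}{2N}\big(y^2\partial_y^2-(N-2)y\partial_y-N\big)\Big\}.$$
Put $y=e^{2iw}$ and $f_N=y^{-N/2}P(y)$. Up to a constant factor and the
dilation $y\to e^{-\tau/2N}y$, this operator is (\ref{flow}) with
$\omega=\tau p^2/8$. A root at $y=0$ gives a factor $e^{iw}$, and $o(N)$
such factors do not affect the proof. Thus the root distributions
converge for all $\tau\in\C$ whenever their initial limit is absolutely
continuous.

If that limit has compact support and Lipschitz Cauchy transform $m_0$,
then $m=2i(ym_0(y)-\frac12)$ is bounded and Lipschitz in $w$. For small
$\tau$, Theorem \ref{T3} gives equation (\ref{HJ}) and the transport map
\be y\mapsto y\exp\{\tau(ym_0(y)-\tfrac12)\}. \ee
This proves the convergence and the short time assertions of the
multiplicative conjecture. We do not address compactness of the support
for large $\tau$.

\section{Iterated B\"acklund Transformation}

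The substitution $\Phi\to\partial_z\Phi$ commutes with (\ref{hier}). It
removes one vortex and acts on the gauge field by
$A\to A+\partial_{\bar z}\log A$. Repeating it $k\approx\tau N$ times
gives a discrete flow, to which the same method applies.

\begin{thm}\label{T5}
Let $f_N$ and $\mu$ be as in Theorem \ref{T1}, normalized by
(\ref{poly}), and let $\mu$ have compact support. If
$k/N\to\tau\in(0,1)$, then $D^kf_N$ has exponent
\be U_\tau(z)=\tau\log\frac\tau e+\inf_\Gamma\max_{w\in\Gamma}\,
[\,u(w)-\tau\log|w-z|\,], \ee
where $\Gamma$ runs over polygonal cycles with winding number one about
$z$. The vortex distributions converge weakly to $\Delta U_\tau/2\pi$,
which has mass $1-\tau$.
\end{thm}

\begin{proof}
Let $v$ be a subsequential exponent of $D^kf_N$. Cauchy's formula for the
derivative gives $v\le U_\tau$, as in Lemma \ref{up}. For the converse,
translate the given point to the origin and take $c>v(0)$. Split the
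Laurent series
$$k!\,N^{-k}f_N(w)\,w^{-k-1}=\Psi_+(w)-\Psi_-(w)$$
into an entire part and a part vanishing at infinity. The left side has
exponent $F=u-\tau\log|w|+\tau\log(\tau/e)$. Along a further subsequence
$\Psi_\pm$ have exponents $\psi_\pm$, and $\psi_-$ is bounded above near
infinity.

If $D^kf_N=\sum_jd_jw^j$, then
$\Psi_+=\sum_{j\ge1}\binom{k+j}{j}^{-1}d_jw^{j-1}$. By (S2) and Cauchy's
inequality, $\psi_+\le c$ near $0$. By Lemma \ref{min},
$\min(\psi_+,\psi_-)$ is subharmonic in $\C\setminus\{0\}$. It is bounded
above, so it is constant by Liouville's theorem, and the constant is at
most $c$. Near infinity $F\to+\infty$, so $\psi_+\ge F$ and therefore
$\psi_-\le c$ there.

Thus the open sets $\{\psi_\pm<c+\varepsilon\}$ cover the plane. The
first contains the origin, and the second contains a neighbourhood of
infinity. Label the squares of a fine grid by $\pm$ accordingly, with $+$
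near $0$ and $-$ far away. The boundary of the union of the $+$ squares
winds once about $0$, and on it
$F\le\max(\psi_+,\psi_-)<c+\varepsilon$. Hence $U_\tau(0)\le v(0)$.

Since $U_\tau$ depends only on $\mu$ and $\tau$, we may compute its mass
from polynomials whose zeroes lie in the support of $\mu$. Then the
$N-k$ zeroes of $D^kf_N$ stay bounded by the Gauss-Lucas theorem, and its
leading coefficient has modulus $e^{O(N)}$. So $U_\tau\not\equiv-\infty$
and the mass is $1-\tau$.
\end{proof}

Let $\mu$ be rotation invariant, with radial quantile function $Q$. The
universality conjecture, which goes back to \cite{OS} and is stated in
\cite{HP}, predicts that the limit is the rotation invariant measure with
radii
\be Q(\alpha)\,(1-\tau/\alpha),\qquad \tau<\alpha<1, \label{radial}\ee
where $\alpha$ carries Lebesgue measure. Absolute continuity of $\mu$ is
proposed in \cite{HP} as a hypothesis. For every compactly supported
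rotation invariant $\mu$, formula (\ref{radial}) is known for a special
sequence with zeroes equally spaced on concentric circles \cite{NV},
\cite{HP}. By Theorem \ref{T5} it therefore holds for every sequence when
$\mu$ is absolutely continuous, which proves the conjecture in that form.

Other earlier results concern independent zeroes \cite{Jalowy},
\cite{ORourke} and powers of a fixed polynomial \cite{BHS}. A preprint of
J. Chandler, which we know only from its description in \cite{HV},
applies contour integrals to repeated differentiation in order to treat
the Hall-Ho conjecture.

\section{Regular and Random Vortex Sheets}

The assumption on $\mu$ in Theorem \ref{T2} cannot be dropped for any
flow; for $n=2$ see \cite{HHJK}. Since $\re\omega$ is harmonic and not
affine, there are $b_1,b_2$ with midpoint $b_0$ such that
$2\re\omega(b_0)>\re\omega(b_1)+\re\omega(b_2)$. The two sequences
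\be f_N=e^{Nb_1w}+e^{Nb_2w}+\lambda e^{Nb_0w},\qquad\lambda=0,1, \ee
have the same exponent, and $\mu$ is a uniform sheet on a line. After the
flow their exponents are the maxima of $\re(b_jz+\omega(b_j))$ over
$j=1,2$ and over $j=0,1,2$. The first sheet is only translated, while the
second splits in two.

For randomly placed vortices the minimax remains valid on sheets.

\begin{thm}\label{T6}
Let $\mu$ be a compactly supported probability measure whose potential
$u(w)=\int\log|w-\zeta|\,d\mu(\zeta)$ is finite and continuous. Let
$f_N=\prod_{k\le N}(w-z_k)$, with $z_k$ independent of law $\mu$. Then
for every $\omega$, in probability, $N^{-1}\log|\Phi_N|\to U$ in
$L^1_{loc}$ and the vortex distributions converge weakly to
$\Delta U/2\pi$.
\end{thm}

We first localize Theorem \ref{T2}. Given $z_0$, we call the numbers
$u(w)+h_\alpha(w-z_0)$ the levels of the point $w$. On the set $Z$ of
Lemma \ref{sub} they are defined by continuity.

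\begin{lem}\label{loc}
Assume (\ref{A}) with $u$ continuous, and let $c=U(z_0)$ be finite. Let
$O\supset Z$ be an open set in which $\mu$ has no singular continuous
part, and suppose that no point outside $O$ has $c$ as a level. Then
$v(z_0)=c$ for every subsequential exponent $v$.
\end{lem}

\begin{proof}
Suppose $v(z_0)<c$. By Lemmas \ref{inf} and \ref{grid}, $\sup\phi=c$, and
the set $\{\phi=c\}$ is compact and nonempty. We show that it is open,
which is impossible. At its points in $O$ this follows from Lemma
\ref{sub} and the maximum principle.

Near one of its points outside $O$ we have
$|F_{\eta_\alpha}-c|>\varepsilon$ for all $\alpha$ and some
$\varepsilon>0$. In a smaller disk also $\psi_\gamma<c+\varepsilon$ for
some $\gamma$. For any other $\gamma'$, by (\ref{kmax}), either
$F_{\gamma-\gamma'}>c+\varepsilon$ or $F_{\gamma-\gamma'}<c-\varepsilon$
throughout this disk. By (\ref{bal}), in the first case
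$\psi_{\gamma'}>\psi_\gamma$, and in the second
$\max(\psi_{\gamma'},c-\varepsilon)=\max(\psi_\gamma,c-\varepsilon)$.
Hence $\max(\phi,c-\varepsilon)=\max(\psi_\gamma,c-\varepsilon)$ is
subharmonic in the disk, and the maximum principle applies again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T6}]
Almost surely (\ref{A}) holds. For fixed $w\ne w'$, the set of $z_0$ for
which $w$ and $w'$ have a common level has zero area. Indeed, locally the
difference of two levels is harmonic in $z_0$, and its complex gradient
$p_\alpha(w-z_0)-p_\beta(w'-z_0)$ is nonzero because $\omega'$ takes
different values at these two points. Since $\mu$ has no atoms, Fubini's
theorem shows that for almost every $z_0$ the points with any given level
form a $\mu$-null set. We call $z_0$ good if this holds and $U(z_0)$ is
finite. By Lemmas \ref{rev} and \ref{up}, almost every point is good.

Fix a good $z_0$ and a closed disk $E$ centered at it. The points of the
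support with level $U(z_0)$, together with $Z$, form a compact
$\mu$-null set. Let $O$ be a neighbourhood of it with $\mu(O)$ small. By
Dini's theorem, continuity of $u$ implies that
$\int\log^+(r/|x-y|)\,d\mu(x)\to0$ as $r\to0$, uniformly in $y$. Hence
$$\beta(O)=\sup_y\int_O\log^+\frac1{|x-y|}\,d\mu(x)\to0
\qquad\mbox{as }\mu(O)\to0 .$$

Displace every vortex lying in $O$ by an independent vector, uniform in a
disk of radius $s<1$ about the origin. The new law is absolutely
continuous in $O\cup(\C\setminus{\rm supp}\,\mu)$. Its potential
$\tilde u\ge u$ is continuous and tends to $u$ uniformly as $s\to0$. By
(\ref{minimax}), $0\le\tilde U-U\le\sup(\tilde u-u)$. So for small $s$
Lemma \ref{loc} applies to the displaced vortices, and almost surely
their solution $\tilde\Phi_N$ satisfies
\be \liminf N^{-1}\log\max_E|\tilde\Phi_N|\ge U(z_0). \label{tilde}\ee

Let the disk $|x|\le R$ contain the 1-neighbourhood of the support.
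Condition on the set $I=\{k\le N:z_k\in O\}$ and on the vortices outside
$O$. Let $\mathcal M_N$ be the maximum of $|\Phi_N(z)|$ over $z\in E$ and
over all positions in $|x|\le R$ of the vortices with $k\in I$. It is at
least $\max_E|\Phi_N|$ and at least $\max_E|\tilde\Phi_N|$.

The value $\Phi_N(z)$ is affine in each position. An affine function $l$
with zero $y$ satisfies, for $|x|,|x'|\le R$,
$$\log|l(x)|\ge\log|l(x')|-\log(1+2R)-\log^+\frac1{|x-y|} ,$$
and for a constant function there is no loss. Start from a maximizer and
replace its positions one at a time by the random ones. At each step $y$
is independent of the new position, whose conditional law is
$\mu|_O/\mu(O)$. As the mean of $|I|$ is $N\mu(O)$, we obtain
$$\mathbb E\,\Big[\frac1N\log\frac{\mathcal M_N}{\max_E|\Phi_N|}\Big]
\le\mu(O)\log(1+2R)+\beta(O).$$
The random variable here is nonnegative, and the right side is
arbitrarily small. Markov's inequality and (\ref{tilde}) give
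\be N^{-1}\log\max_E|\Phi_N|\ge U(z_0)-o(1)\qquad\mbox{in probability.}
\label{prob}\ee

Choose countably many good points $z_0$ such that the pairs
$(z_0,U(z_0))$ are dense in the graph of $U$ over the good set. Any
subsequence has a further one along which (\ref{prob}) holds almost
surely for all these points and all disks of rational radius. By (S2) and
upper semicontinuity, every exponent $v$ arising from it satisfies
$v\ge U$ at the chosen points, and then at all good points. By Lemma
\ref{up}, $v=U$ almost everywhere. The argument of Section 5 shows that
no mass escapes, and the theorem follows.
\end{proof}

For $n=2$ and independent zeroes, Jalowy \cite{Jalowy} proved almost sure
convergence for small times and Lipschitz Cauchy transform. Theorem
\ref{T6} gives only convergence in probability, but it covers all flows,
all times, and measures such as arc length on a smooth curve. For
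deterministic vortices we leave open which singular continuous
distributions have a universal evolution.

\end{document}
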